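# Minimal flows and subshifts without characteristic measures

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All groups are countable and all measures are Borel probability measures. A *$G$-flow* is a continuous action of $G$ on a nonempty compact Hausdorff space $X$. Its automorphism group $\operatorname{Aut}(X)$ consists of the homeomorphisms commuting with $G$. A measure is *characteristic* if it is $\operatorname{Aut}(X)$-invariant. A *$G$-subshift* is a subflow of $A^G$ with $A$ **finite**, where $(gx)(u)=x(g^{-1}u)$.

### Previous results

Frisch, Seward and Zucker [FSZ], building on [Z], proved that for every infinite $G$ there is a free $(G\times F_2)$-flow which is $G$-minimal and has no $F_2$-invariant measure. So $G$ has a minimal flow without a characteristic measure. Suzuki [Su] adapted their method to construct amenable actions of free groups. Both arguments use the tree structure of $F_2$. Bernshteyn and Frisch [BF] greatly generalized the minimal subdynamics part of [FSZ]. None of these constructions gives a $G$-subshift without a characteristic measure, since a $(G\times F_2)$-subshift need not be a $G$-subshift.

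Frisch and Tamuz [FT] proved that a subshift over a finitely generated group has a characteristic measure if it has $e^{o(r)}$ patterns on balls of radius $r$. This covers zero-entropy $\mathbb Z$-subshifts. They asked whether every $\mathbb Z$-subshift has a characteristic measure [FT, Question 1.3], and noted that they knew no counterexample over any group. The answer is positive for language stable $\mathbb Z$-subshifts [CK] and for period stable ones [CCKP]. The latter paper, from 2026, treats the general question as open.

### New results

**Theorem A.** Let $G$ be infinite and let $H$ be any non-amenable group.

1. There is a free $(G\times H)$-flow $X$ on the Cantor set which is $G$-minimal and has no $H$-invariant measure.
2. If $H$ is exact, the $H$-action can in addition be made topologically amenable.
3. Suppose $G$ is non-amenable, or has a quotient $\Lambda\wr\mathbb Z$ with $\Lambda$ finite and nontrivial. Then $X$ can in addition be taken to be a $G$-subshift.

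Part 1 extends the main theorem of [FSZ] from $F_2$ to every group for which it could hold. Part 3 gives free minimal *subshifts* without characteristic measures, even over the amenable group $(\mathbb Z/2)\wr\mathbb Z$.

Some hypothesis on $G$ is needed in part 3. The next theorem determines exactly which groups have a subshift without a characteristic measure.

**Theorem B.** Every $G$-subshift has a characteristic measure if and only if every finitely generated subgroup of $G$ is virtually cyclic (possibly finite). Moreover:

1. Every $\mathbb Z$-subshift has a characteristic measure of maximal entropy.
2. If $G$ is not locally virtually cyclic, there is a free $G$-subshift on which $F_2$ acts by automorphisms with no invariant measure.
3. Some $\mathbb Z^2$-subshift with $e^{O(r)}$ patterns on $r\times r$ squares, and hence with zero entropy, has no characteristic measure.

Part 1 answers the question of Frisch and Tamuz, and part 3 shows that their growth condition is sharp. The examples in Theorem B are not minimal. I do not know whether Theorem A(3) holds for the remaining amenable groups that are not locally virtually cyclic, such as $\mathbb Z^2$, even with $H=F_2$.

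Section 2 proves Theorem A. Sections 3–5 prove Theorem B and are independent of Section 2.

## 2. Proof of Theorem A

Put $\Gamma=G\times H$. Call a $\Gamma$-flow *good* if it is zero-dimensional, metrizable, free and $G$-minimal. Since $G$ is infinite, a good flow is a Cantor set. A *BP set* is a set with the Baire property. We use two known results.

* **Good flows exist.** This is the minimal subdynamics theorem of [FSZ], applied to the infinite normal subgroup $G$ of $\Gamma$. The flow is constructed there inside $(2^{\mathbb N})^\Gamma$.
* **Marks–Unger** [MU]. If an action by Borel automorphisms on a Polish space has a paradoxical decomposition, then it has one with BP pieces.

Free actions of non-amenable groups are paradoxical. So if a non-amenable group acts freely and continuously on a Cantor set $M$, then:

$(*)$ there are injections $\tau_0,\tau_1:M\to M$ with disjoint images, and a finite BP partition $\mathcal P$ of $M$, such that each $\tau_i$ agrees with a group element on each piece of $\mathcal P$.

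### 2.1. Making BP sets clopen

**Lemma 1.** Let $M$ be good, and let $\mathcal A$ be a countable $\Gamma$-invariant algebra of BP subsets of $M$ containing the clopen sets. The Stone space $X_{\mathcal A}$ of $\mathcal A$ modulo meager sets is a good flow extending $M$. If $\mathcal A$ is generated by the $G$-translates of finitely many sets, then $X_{\mathcal A}$ is $G$-conjugate to a $G$-subshift.

*Proof.* Nonempty clopen sets are nonmeager, so the clopen algebra of $M$ embeds equivariantly in the quotient algebra. Hence $X_{\mathcal A}$ extends $M$ and is free. It is zero-dimensional and metrizable.

A nonmeager $B\in\mathcal A$ is comeager in some nonempty open set. By minimality, finitely many $G$-translates of $B$ cover $M$ up to a meager set. Thus the $G$-translates of any nonempty clopen subset of $X_{\mathcal A}$ cover $X_{\mathcal A}$. This is $G$-minimality.

Finally, finitely many generators give a finite clopen partition whose $G$-translates separate points. Coding by this partition is a conjugacy with a subshift. ∎

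**Proof of A(1).** Take a good $M$ and apply $(*)$ to the action of $H$. Let $\mathcal A$ be any algebra as in Lemma 1 that contains $\mathcal P$. Then $X_{\mathcal A}$ contains two disjoint clopen sets, each $H$-equidecomposable with the whole space using clopen pieces. An $H$-invariant measure would give both sets measure $1$. ∎

**Proof of A(2).** Fix a finite symmetric $S\subset H$ and an integer $R\ge1$. By [O], exactness gives a map $\eta:H\to\operatorname{Prob}(H)$ with finite range such that
$$\|\eta_{su}-s\eta_u\|_1\le 1/R\qquad(s\in S,\ u\in H).$$

Let $d$ be the path metric of the $S$-Schreier graph on $M$. By [CJMST, Theorem 4.8(b)], this graph has asymptotic separation index at most $1$ on a comeager $\langle S\rangle$-invariant Borel set. So that set has a Borel partition $U_0\sqcup U_1$ for which each $V_i=\{m:d(m,U_i)\le R\}$ induces a graph with finite components.

Choose a base point in each component in a Borel way. For $m\in V_i$, let $u_i(m)\in H$ be the element sending the base point of its component to $m$. Put
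$$f_i(m)=\max\Big(0,1-\frac{d(m,U_i)}R\Big),\qquad q_m=\sum_{i:\,m\in V_i}f_i(m)\eta_{u_i(m)},\qquad p_m=\frac{q_m}{\|q_m\|_1}.$$
If $f_i(m)>0$, then $u_i(sm)=su_i(m)$ for $s\in S$. Hence $\|q_{sm}-sq_m\|_1\le4/R$. Since $\|q_m\|_1\ge1$, we get $\|p_{sm}-sp_m\|_1\le8/R$.

The map $p$ has finite range. Include its level sets, for all $S$ and $R$, in the algebra $\mathcal A$ used for A(1). Each $p$ then induces a locally constant map $X_{\mathcal A}\to\operatorname{Prob}(H)$ satisfying the same inequality everywhere. This is topological amenability. ∎

### 2.2. Passing to a finite alphabet

The properties in A(1) and A(2) pass to extensions. To obtain an extension that is a subshift, we construct a single set that encodes all of its own $H$-translates. Using non-amenability to compress information in this way is in the spirit of Seward [Se].

**Lemma 2.** Let $H$ act on a measurable space $W$. Let $\tau_0,\tau_1:W\to W$ be injections with disjoint images that send measurable sets to measurable sets. Let $\mathcal C$ be a countable family of measurable sets. Then there is a measurable $O\subset W$ such that every $C\in\mathcal C$, and every $hO$ with $h\in H$, equals $(\tau_1^j\tau_0)^{-1}(O)$ for some $j\ge0$.

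*Proof.* The injections $\sigma_j=\tau_1^j\tau_0$ have pairwise disjoint images. Choose an injection $j:\mathcal C\sqcup H\to\mathbb N$, and set
$$O_0=\bigcup_{C\in\mathcal C}\sigma_{j(C)}(C),\qquad O_{n+1}=\bigcup_{h\in H}\sigma_{j(h)}(hO_n),\qquad O=\bigcup_nO_n.$$
Then $O=O_0\cup\bigcup_h\sigma_{j(h)}(hO)$. Disjointness of the images gives $\sigma_{j(C)}^{-1}(O)=C$ and $\sigma_{j(h)}^{-1}(O)=hO$. ∎

**Proof of A(3) for non-amenable $G$.** Let $M$ now be the flow constructed in §2.1. Apply $(*)$ to the action of $G$ on $M$, and write $\tau_i=g_{i,P}$ on $P\in\mathcal P$. Apply Lemma 2 to $M$ with its BP sets, taking $\mathcal C$ to consist of the clopen sets and all $hP$ with $h\in H$, $P\in\mathcal P$.

Let $\mathcal A$ be the algebra generated by the $G$-translates of $O$ and of the members of $\mathcal P$. It is closed under preimages by $\tau_0$ and $\tau_1$, because
$$\tau_i^{-1}(B)=\bigcup_{P\in\mathcal P}P\cap g_{i,P}^{-1}B.$$
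So $\mathcal A$ contains the clopen sets, all $hP$ and all $hO$. Since $H$ commutes with $G$, it follows that $\mathcal A$ is $\Gamma$-invariant. Lemma 1 finishes the proof. ∎

**Proof of A(3) for lamplighter quotients.** First let $G=\Lambda\wr\mathbb Z=(\bigoplus_{\mathbb Z}\Lambda)\rtimes\langle t\rangle$. Let $Z$ be the $(\mathbb Z\times H)$-flow constructed in §2.1, with $T$ generating the $\mathbb Z$-action. Define an action of $\Gamma$ on $M=Z\times\Lambda^{\mathbb Z}$ as follows. The group $H$ acts on $Z$, the group $\bigoplus\Lambda$ acts on $\Lambda^{\mathbb Z}$ by left multiplication, and
$$t(z,\omega)=(Tz,(\omega_{n-1})_n).$$

An element with nontrivial image in $\mathbb Z\times H$ moves $z$, and any other nontrivial element moves $\omega$. So $M$ is free. The orbits of $\bigoplus\Lambda$ are dense in $\Lambda^{\mathbb Z}$ and $T$ is minimal, so $M$ is good.

Let $W=Z\times\Lambda^{\{0,1,\dots\}}$, and let $\pi:M\to W$ be the restriction map, which is $H$-equivariant. Fix $a_0\ne a_1$ in $\Lambda$ and put
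$$\tau_i(z,\omega_0\omega_1\cdots)=(Tz,a_i\omega_0\omega_1\cdots).$$
Apply Lemma 2 to $W$ with its Borel sets, taking $\mathcal C$ to be the clopen sets. Let $\mathcal A$ be generated by the $G$-translates of $\pi^{-1}O$ and of the sets $P_a=\{\omega_{-1}=a\}$, $a\in\Lambda$.

Let $g_{i,a}\in G$ be $t$ followed by multiplication of coordinate $0$ by $a_ia^{-1}$. Then $\pi g_{i,a}=\tau_i\pi$ on $P_a$, so
$$\pi^{-1}\tau_i^{-1}B=\bigcup_{a\in\Lambda}P_a\cap g_{i,a}^{-1}\pi^{-1}B .$$
Thus $\mathcal A$ contains every $h\pi^{-1}O$ and the preimage of every clopen subset of $W$. Translating by powers of $t$, it contains all clopen subsets of $M$. The sets $P_a$ are $H$-invariant, so $\mathcal A$ is $\Gamma$-invariant and Lemma 1 applies.

Now suppose $G$ maps onto $\Lambda\wr\mathbb Z$. The flow $X$ just constructed is also a minimal $G$-subshift. By [BF, §1.2], for every minimal metrizable $G$-flow $X$ there is a free minimal subshift $Y\subset2^G$ such that $X\times Y$ is minimal. Let $H$ act trivially on $Y$. Then $X\times Y$ has all the required properties. ∎

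## 3. Existence of characteristic measures

The next proof uses the random-walk entropy method of Furstenberg and Kaimanovich–Vershik [KV]. If a stationary measure were not invariant, a window of length $O(n)$ would carry a linear amount of information about $n$ random automorphisms. Automorphisms preserve entropy, and this limits that information to $o(n)$.

**Proposition 3.** Let $X$ be a $\mathbb Z$-subshift and let $S\subset\operatorname{Aut}(X)$ be finite and nonempty. If $\nu$ is shift-invariant and $\nu=|S|^{-1}\sum_{s\in S}s\nu$, then $s\nu=\nu$ for all $s\in S$.

*Proof.* For a shift-invariant measure $\mu$, let $\operatorname{Ent}_L(\mu)$ be the Shannon entropy of its marginal on $[-L,L]$. Its Kolmogorov–Sinai entropy satisfies
$$h(\mu)=\lim_L\frac{\operatorname{Ent}_L(\mu)}{2L+1}=\inf_L\frac{\operatorname{Ent}_L(\mu)}{2L+1},$$
and $h(\varphi\mu)=h(\mu)$ for every automorphism $\varphi$.

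Choose $r\ge1$ such that every $s^{-1}$, $s\in S$, is a block code of radius $r$. Fix $R\ge0$. Let $s_1,\dots,s_n,y$ be independent, with each $s_j$ uniform in $S$ and $y$ of law $\nu$. Put
$$x_j=s_{j+1}\cdots s_ny\quad(0\le j\le n),\qquad L=R+rn,\qquad w=x_0|_{[-L,L]}.$$
Every $x_j$ has law $\nu$. Conditionally on $s_1,\dots,s_n$, the law of $x_0$ is $s_1\cdots s_n\nu$, which is shift-invariant with entropy $h(\nu)$. So the mutual information satisfies
$$I(s_1,\dots,s_n;w)\le\operatorname{Ent}_L(\nu)-(2L+1)h(\nu)=o(n).\tag{1}$$

Let $\kappa=I(s;(sy)|_{[-R,R]})$, where $s$ is uniform in $S$ and independent of $y$. Since $x_{j-1}=s_{j-1}^{-1}\cdots s_1^{-1}x_0$, the word $x_{j-1}|_{[-R,R]}$ is a function of $w,s_1,\dots,s_{j-1}$. The pair $(s_j,x_{j-1})=(s_j,s_jx_j)$ has the law of $(s,sy)$ and is independent of $s_1,\dots,s_{j-1}$. The chain rule therefore gives
$$
\begin{aligned}
I(s_1,\dots,s_n;w)&=\sum_{j=1}^nI(s_j;w\mid s_1,\dots,s_{j-1})\\
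&\ge\sum_{j=1}^nI\big(s_j;x_{j-1}|_{[-R,R]}\mid s_1,\dots,s_{j-1}\big)=n\kappa .
\end{aligned}
$$
By (1), $\kappa=0$. So $s$ is independent of $(sy)|_{[-R,R]}$, which means that every $s\nu$ agrees with $\nu$ on $[-R,R]$. Since $R$ was arbitrary, $s\nu=\nu$. ∎

**Proof of B(1).** On a subshift, entropy is affine and upper semicontinuous. So the set $Q$ of measures of maximal entropy is nonempty, compact and convex. It is also $\operatorname{Aut}(X)$-invariant.

For each finite nonempty $S\subset\operatorname{Aut}(X)$, the continuous affine map $\nu\mapsto|S|^{-1}\sum_ss\nu$ has a fixed point in $Q$. By Proposition 3 this point is $S$-invariant. By compactness, some member of $Q$ is invariant under all automorphisms. ∎

**Proof of the "if" direction of Theorem B.** Let $G$ be locally virtually cyclic and let $X\subset A^G$ be a subshift. By compactness it suffices to find an $S$-invariant measure for each finite symmetric $S\subset\operatorname{Aut}(X)$.

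There is a finite $D\subset G$ such that $(sx)(u)$ is a function of $(x(ud))_{d\in D}$ for each $s\in S$. Write $G$ as an increasing union of finitely generated subgroups $G_i\supset D$. Each $s\in S$ induces an automorphism of the $G_i$-subshift $X_i=\{x|_{G_i}:x\in X\}$.

Each $X_i$ has an $S$-invariant measure. If $G_i$ is finite, take the uniform measure. Otherwise $X_i$ is a subshift, on a larger finite alphabet, over an infinite cyclic subgroup of finite index, and B(1) applies.

Lift this measure to a measure $\mu_i$ on $X$. For $s\in S$, the measures $s\mu_i$ and $\mu_i$ agree on cylinders supported in $G_i$. So any weak* limit point of $(\mu_i)$ is $S$-invariant. ∎

## 4. Subshifts without characteristic measures

A *ladder* in $G$ is a sequence of subsets $L_0,L_1,\dots$ for which there are a finite symmetric $D\subset G$ and an integer $b$ such that:

* $L_0=G$;
* $L_i\subset L_{i+1}D$ for all $i$;
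* each element of $G$ lies in at most $b$ of the sets $L_i$.

A ladder lets a finite-alphabet configuration hold an infinite stack whose top is visible at every site.

**Proposition 4.** If $G$ has a ladder, then $F_2$ acts by automorphisms on some $G$-subshift with no invariant measure.

*Proof.* Successively replace $L_{i+1}$ by $L_{i+1}\cap L_iD$. The result is still a ladder, and now also $L_{i+1}\subset L_iD$.

Call $(g,i)$ a *cell at $g$* if $g\in L_i$. List the cells at $g$ in increasing order of $i$. The list has length at most $b$ and begins with $(g,0)$. For each cell $(g,i)$ choose an *upper neighbor* $(gd,i+1)$ and, if $i>0$, a *lower neighbor* $(gd',i-1)$. Take $d$ and $d'$ to be the first suitable elements in a fixed ordering of $D$. The *address* of a neighbor consists of this element of $D$ and the neighbor's position in its own list. There are finitely many possible addresses.

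Let $\Sigma=\{\alpha^{\pm1},\beta^{\pm1}\}$ be the standard generating set of $F_2$. The group $F_2$ acts on infinite reduced words $\xi=\xi_0\xi_1\cdots$. A generator $s$ deletes $\xi_0$ if $\xi_0=s^{-1}$, and prepends $s$ otherwise.

Define $x_\xi(g)$ to be the list recording, for each cell $(g,i)$, the letter $\xi_i$ and the addresses of the cell's neighbors. The number $i$ is not recorded, so the alphabet is finite. Let $X$ be the closure of the set of all translates of all $x_\xi$.

For $s\in\Sigma$, define a block code $\Phi_s$ on $X$. It leaves the addresses unchanged and acts on the letters at a site as follows.

* If the first letter in the list is $s^{-1}$, every entry copies the letter of its upper neighbor.
* Otherwise the first entry receives $s$, and every other entry copies the letter of its lower neighbor.

Then $\Phi_sx_\xi=x_{s\xi}$. By continuity and equivariance, $\Phi_s$ preserves $X$ and has inverse $\Phi_{s^{-1}}$. So $F_2$ acts on $X$ by automorphisms.

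Let $C_s\subset X$ be the clopen set on which the first letter at the identity is $s$. These four sets partition $X$, and $\Phi_s(X\setminus C_{s^{-1}})\subset C_s$. An invariant measure would satisfy $\mu(C_s)+\mu(C_{s^{-1}})\ge1$ for both $s=\alpha$ and $s=\beta$, which is impossible. ∎

### A ladder in $\mathbb Z^2$

We use a version of the H-tree layout from circuit design. For $k\ge0$, let $N_k$ be the set of points both of whose coordinates are odd multiples of $2^k$. If $x$ is an odd multiple of $2^k$, exactly one of $x\pm2^k$ is an odd multiple of $2^{k+1}$. So from each point of $N_k$ there is a unique path to $N_{k+1}$ consisting of a horizontal segment of length $2^k$ followed by a vertical segment of length $2^k$.

For $0\le t<2^{k+1}$, let $L_{2^{k+1}+t}$ be the set of positions of these paths after $t$ steps. Put $L_0=L_1=\mathbb Z^2$ and $D=\{-1,0,1\}^2$. Consecutive sets lie in each other's $D$-neighborhoods.

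Consider a point of $L_{2^{k+1}+t}$.

* If $t<2^k$, its second coordinate has $2$-adic valuation $k$, and its first is at distance $2^k-t$ from the odd multiples of $2^{k+1}$.
* If $t\ge2^k$, its first coordinate has valuation $k+1$, and its second is at distance $2^{k+1}-t$ from those multiples.

In each case the point determines $(k,t)$. So each point lies in at most four sets, and we have a ladder.

**Proof of B(3).** Apply Proposition 4 to this ladder, and consider a square of side $2^m$. The cells with $i<2^{m+2}$, together with their addresses, form a pattern of period $2^{m+2}$ in each direction. Their letters are determined by the first $2^{m+2}$ letters of $\xi$. All other cells lie on rows or columns whose coordinate is divisible by $2^{m+1}$. At most one such row and one such column meet the square. So the square carries $e^{O(2^m)}$ patterns. ∎

### General groups

Section 5 proves the following.

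**Proposition 5.** Let $G$ be finitely generated, with balls $B(r)$ satisfying $\log|B(r)|/\log r\to\infty$. Then $G$ has a ladder.

**Proof of B(2) and of the "only if" direction.** Let $G_0\le G$ be finitely generated and not virtually cyclic. Gromov's theorem, in the form proved in [DW], says that a finitely generated group whose growth is bounded by a polynomial at infinitely many radii is virtually nilpotent. A finitely generated virtually nilpotent group that is not virtually cyclic contains $\mathbb Z^2$. So either $G_0$ contains $\mathbb Z^2$ or Proposition 5 applies to $G_0$.

In both cases a subgroup of $G$ has a ladder. Copying it to every left coset gives a ladder in $G$, so Proposition 4 applies. To obtain freeness, take the product with a free $G$-subshift, which exists by [GJS], and let $F_2$ act trivially on that factor. ∎

## 5. Proof of Proposition 5

We build sparse random trees from large scales down to small ones. The sets $L_i$ will record height in these trees. We use three standard tools.

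* If independent events have probabilities summing to at most $\theta$, then at least $K$ of them occur with probability at most $\theta^K$.
* If $Y$ is a sum of independent $[0,\lambda]$-valued variables with $\mathbb EY\le2$, and $0<\delta\le1$, then $\mathbb P(|Y-\mathbb EY|>\delta)\le2e^{-\delta^2/(5\lambda)}$. This follows from Bernstein's inequality.
* The Lovász local lemma. Suppose each bad event depends on finitely many independent finite-valued variables, has probability at most $p$, and shares variables with at most $\Delta$ bad events, including itself. If $ep\Delta\le1$, some outcome avoids all bad events. This holds for infinite families by compactness.

### 5.1. Parameters

Use the left-invariant word metric. Fix a geodesic $[g]$ from $1$ to each $g\in G$, and a geodesic ray $\rho$ with $\rho(0)=1$. Put
$$n_k=2^{\lfloor1.01^k\rfloor},\qquad m_k=n_k/n_{k-1},\qquad s_k=\lceil n_k^{0.01}\rceil,\qquad \ell_k=\lceil n_k^{0.03}\rceil .$$
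By the growth hypothesis, there are radii $r_k=n_k^{o(1)}$ and sets $A_k,A_k'\subset B(r_k)$ with
$$|A_k|=\lceil n_k^{0.2}\rceil,\qquad|A_k'|=n_k^2.$$
Let $\bar A_k=\bigcup_{a\in A_k}[a]$. Let $\nu_k$ be the law of $aa'$ for independent uniform $a\in A_k$ and $a'\in A_k'$. Then $\nu_k(g)\le n_k^{-2}$ for all $g$.

Fix $K=200$ and an integer $c$ with $24\cdot1.01^{-c}<0.001$. Each numerical inequality below holds for all large $k$, and we fix $k_0$ so that all of them hold for $k\ge k_0$. In particular,
$$n_{k-1}\ge n_k^{0.99},\qquad m_ks_k\le\ell_{k-1},\qquad3\ell_{k-1}\le\ell_k,\qquad2r_k+1\le\ell_k .$$

A *$k$-wire from $p\in G$* is specified by $a\in A_k$ and $a'\in A_k'$. It consists of the three geodesics
$$p[a],\qquad pa[a'],\qquad paa'\rho([0,\ell_k]).$$
The last two form its *tail*, which has at most $2\ell_k$ points. Its *outlets* are the $m_k$ points
$$paa'\rho(\ell_k-2\ell_{k-1}-js_k),\qquad1\le j\le m_k .$$
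Distinct outlets of one wire are at distance at least $s_k$.

Put $T_k=\{1\}$ for $k<k_0$. For $k\ge k_0$, let $E_k$ be the product set $T_{k-c}^8$, and let $T_k$ be the smallest symmetric set containing $T_{k-1}$, $E_k$ and all $k$-wires from $1$. Those wires cover at most $n_k^{2.3}$ points. Induction and the choice of $c$ give
$$|T_k|\le n_k^3,\qquad T_k\subset B(2\ell_k),\qquad|E_k|\le n_k^{0.001},\qquad E_k\subset B(n_k^{0.001}).\tag{2}$$

### 5.2. Choosing the wires

Fix $N>k_0$. We construct multisets $P_N,P_{N-1},\dots,P_{k_0}$ in $G$, and count their members with multiplicity. For $k>k_0$ we choose one $k$-wire from each member of $P_k$. Let $U_k$ be the union of the kept $j$-wires with $j\ge k+c$. A chosen $k$-wire is *kept* if it is disjoint from $U_kE_k$. We let $P_{k-1}$ be the multiset of outlets of the kept $k$-wires.

We will arrange the following for every $x\in G$.

* $(\mathrm a_k)$ $\ \big|n_k\sum_{p\in P_k}\nu_k(p^{-1}x)-1\big|\le1/k$.
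* $(\mathrm b_k)$ At most $K$ members of $P_k$ lie in $xE_k\bar A_k^{-1}$.
* $(\mathrm c_k)$ At most $K$ chosen $k$-wires have tails meeting $xE_k$ (for $k>k_0$).

Conditions $(\mathrm b_k)$ and $(\mathrm c_k)$ imply:
$$\text{at most }2K\text{ chosen }k\text{-wires meet }xE_k.\tag{3}$$

**Start.** Put each element of $G$ in $P_N$ independently with probability $1/n_N$. The normalized sum in $(\mathrm a_N)$ has mean $1$ and summands at most $1/n_N$. The count in $(\mathrm b_N)$ has mean at most $n_N^{-0.7}$. So each condition fails at a given $x$ with probability at most $n_N^{-20}$. Both depend only on the choices in $xT_N^2$, and $|T_N^4|\le n_N^{12}$. The local lemma provides $P_N$.

**Inductive step.** Suppose $P_k$ has been constructed, with $k>k_0$, and write $n=n_k$. We first claim that
$$|U_k\cap xT_k^4|\le n^{0.04}\qquad\text{for all }x.\tag{4}$$

Suppose a kept $j$-wire and a kept $j'$-wire both meet $xT_k^4$, where $k+c\le j\le j'$. They contain points $v$ and $v'$ with $v\in v'T_k^8\subset v'E_j$. The rule for keeping wires forces $j'<j+c$. So at most $c$ values of $j$ occur. Since $T_k^4\subset E_j$, each value contributes at most $2K$ wires by (3). By (2), a geodesic meets $xT_k^4$ in at most $16\ell_k+1$ points. The total is at most $6Kc(16\ell_k+1)\le n^{0.04}$, proving (4).

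Now choose $(a,a')$ uniformly and independently for each member of $P_k$. Fix $x\in G$. We bound the probability that each new condition fails at $x$.

*Condition $(\mathrm c_k)$.* By $(\mathrm b_k)$, every $z\in G$ satisfies $\sum_{p\in P_k}\mathbb P(pa=z)\le K/|A_k|$. For fixed $a'$, the tail is the translate by $pa$ of a fixed set with at most $2\ell_k$ points. Hence
$$\mathbb E\,\#\{\text{tails meeting }xE_k\}\le2\ell_k|E_k|K/|A_k|\le n^{-0.1}.\tag{5}$$
So $(\mathrm c_k)$ fails with probability at most $n^{-0.1K}=n^{-20}$.

*Condition $(\mathrm b_{k-1})$.* Count the outlets of all chosen wires, kept or not. Applying $(\mathrm a_k)$ to each of the $m_k$ outlet positions gives, for every $z\in G$,
$$\big|n_{k-1}\,\mathbb E\,\#\{\text{outlets at }z\}-1\big|\le1/k.\tag{6}$$
The set $xE_{k-1}\bar A_{k-1}^{-1}$ has at most $n^{0.3}$ points and diameter less than $s_k$. So each wire has at most one outlet in it, and the expected number of outlets in it is at most $n^{-0.1}$. The failure probability is again at most $n^{-20}$.

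*Condition $(\mathrm a_{k-1})$.* Let
$$Y=n_{k-1}\sum_{p'\in P_{k-1}}\nu_{k-1}(p'^{-1}x).$$
The set $U_k$ is already fixed, so $Y$ is a sum of independent contributions, one from each wire. Each is at most $\lambda=m_k/n_{k-1}\le n^{-0.98}$. If all wires were kept, (6) would give $|\mathbb EY-1|\le1/k$.

A wire that would contribute if kept has an outlet in $xT_k$. It therefore starts in $xT_k^2$ and lies in $xT_k^3$. If it is not kept, it meets $uE_k$ for some $u\in U_k\cap xT_k^4$. By $(\mathrm b_k)$ and (5), the expected number of wires meeting a given $uE_k$ is at most $K+1$. By (4), discarding wires lowers the mean by at most
$$(K+1)n^{0.04}\lambda\le\frac1{2k^2}.$$
Bernstein's inequality gives $\mathbb P\big(|Y-\mathbb EY|>1/(2k^2)\big)\le n^{-20}$. Since $1/k+1/k^2<1/(k-1)$, condition $(\mathrm a_{k-1})$ fails with probability at most $n^{-20}$.

Thus the bad event at $x$ has probability at most $3n^{-20}$. It depends only on the choices for the finitely many members of $P_k$ in $xT_k^3$. So it shares variables with at most $|T_k^6|\le n^{18}$ bad events. The local lemma completes the inductive step.

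### 5.3. Assigning levels

Give each member of $P_N$ the level $2\ell_N$. Give the $j$th outlet of a $k$-wire the level $2\ell_{k-1}+js_k$. Then every member of $P_k$ has level in $[2\ell_k,3\ell_k]$.

For each kept $k$-wire from $p$, define a walk that starts at $p$ with the level of $p$ and loses one level at each step.

1. Follow the first two geodesics. The level is now $\ell_k+t$ for some $0\le t\le2\ell_k$.
2. Go $\lfloor t/2\rfloor$ steps along the third geodesic and return. Stay in place for one step if $t$ is odd. The level is now $\ell_k$.
3. Traverse the third geodesic, ending at level $0$.

The last traversal passes through each outlet at that outlet's level. The walk visits each point at most six times. Let $L_i$ be the set of points visited at level $i$ by some walk. We check three properties.

*Bounded overlap.* A kept $k$-wire is disjoint from all kept $j$-wires with $j\ge k+c$. By (3), each point lies on at most $2Kc$ kept wires. So it lies in at most $12Kc$ of the sets $L_i$.

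*Upper neighbors.* For $i<2\ell_N$ we have $L_i\subset L_{i+1}B(1)$. Indeed, a non-initial visit at level $i$ is preceded by a visit at level $i+1$ within distance $1$. An initial visit at level $i<2\ell_N$ takes place at an outlet of another kept wire, whose walk makes a non-initial visit there at the same level.

*Density at the bottom.* By $(\mathrm a_{k_0})$, every point of $G$ is within distance $2\ell_{k_0}$ of $P_{k_0}$. Every member of $P_{k_0}$ is within distance $\ell_{k_0+1}$ of $L_0$. Hence $G=L_1D$, where $D=B(2\ell_{k_0}+\ell_{k_0+1}+1)$.

Replace $L_0$ by $G$. The ladder conditions now hold with $b=12Kc+1$, except that $L_i\subset L_{i+1}D$ is known only for $i<2\ell_N$. Neither $b$ nor $D$ depends on $N$. Any limit point as $N\to\infty$, in the compact space $(2^G)^{\mathbb N}$, is a ladder. This proves Proposition 5 and completes the proof of Theorem B. ∎
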